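\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mf}{\mathfrak}
\newcommand{\hf}{\tfrac12}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\zz}{\mathbf{z}}

\begin{document}

\title{Simultaneous Non-vanishing of Prime Quadratic Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The central values of the quadratic twists of a newform are governed by a cusp form of half-integral weight. We use this to study twists by prime numbers of $L$-functions of degree four and higher. Given two newforms, at least one of which has an odd Hecke eigenvalue, we show that both central values twisted by $p$ are non-zero for a positive proportion of primes $p$, unless root numbers forbid it. Under a further condition modulo $2$, the same holds for any number of Hilbert newforms over totally real fields of any degree, twisted by rational primes. No initial non-vanishing is assumed.
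\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $n$ with ring of integers $\OO$, and let $\pi$ be a cuspidal Hilbert newform over $F$ of parallel even weight $2k$, trivial central character and arbitrary level $\mf n$. The word \emph{newform} will always have this meaning, and $F=\Q$ is allowed. We write $\lambda_\pi(\mf p)$ for the Hecke eigenvalues, in the usual normalization in which they are algebraic integers, and $\epsilon(\pi)$ for the root number. All $L$-functions have their center at $s=\hf$. For $\xi\in F^\times$, let $\chi_\xi$ be the character of $F(\sqrt\xi)/F$.

Waldspurger \cite{w2} and Friedberg and Hoffstein \cite{fh} proved that $L(\hf,\pi\otimes\chi_\xi)\ne0$ for some $\xi\in F^\times$ whenever root numbers allow it. Over $\Q$, Hoffstein and Luo \cite{hl} found such twists with a bounded number of prime factors. For elliptic curves, a conjecture of Silverman predicts infinitely many twists of rank zero by $\pm p$ with $p$ prime. Ono \cite{o} and Ono and Skinner \cite{os} confirmed this for curves of small conductor.

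Much less is known for $L$-functions of degree at least four over $\Q$. For cusp forms on $GL(4)$, a non-vanishing twist by a Dirichlet character of unrestricted order was found by Radziwi\l\l\ and Yang \cite{ry}. For quadratic characters, the first case is the question of whether two newforms have a common non-vanishing twist; see \cite[\S1.4]{hk}. Munshi \cite{m} and Kriz and Nordentoft \cite{kn} obtain many common twists starting from one. For elliptic curves over $\Q$, common twists by square-free integers follow from the recently announced proof of Goldfeld's conjecture \cite{oa,gs}. A density theorem for square-free integers, however, says nothing about the primes.

This leads us to ask whether a \emph{prime} twist can make an $L$-function of higher degree non-zero at the center. Fix any isomorphism $\C\cong\overline\Q_2$, and call an algebraic integer \emph{odd} if it becomes a $2$-adic unit.

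\begin{theorem}\label{two}
Let $f_1,f_2$ be newforms over $\Q$ of levels $N_1,N_2$, and suppose that $\lambda_{f_1}(q)$ is odd for some prime $q\nmid 2N_1$. Suppose that $\epsilon(f_1\otimes\chi_d)=\epsilon(f_2\otimes\chi_d)=1$ for some positive integer $d$ prime to $2N_1N_2$. Then the primes $p$ with
\[
L(\hf,f_1\otimes\chi_p)\,L(\hf,f_2\otimes\chi_p)\ne0
\]
have positive lower density.
\end{theorem}

The condition on root numbers is clearly necessary. Twists by $-p$ are obtained by first twisting both forms by $\chi_{-1}$. If $f_1$ belongs to an elliptic curve, the condition on $\lambda_{f_1}$ says that the curve has no rational point of order $2$.

To go beyond degree four, let $\pi_1,\dots,\pi_m$ be newforms over totally real fields $F_1,\dots,F_m$. Let $q$ be an odd prime that splits completely in every $F_i$ and is prime to every level. We say that $q$ \emph{isolates} $\pi_j$ if exactly one of the numbers $\lambda_{\pi_i}(\mf q)$, with $1\le i\le m$ and $\mf q\mid q$, is odd, and this one has $i=j$.

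\begin{theorem}\label{many}
Suppose that each $\pi_j$ has root number $1$ and is isolated by some prime. Then the rational primes $p$ with
\[
L(\hf,\pi_1\otimes\chi_p)\cdots L(\hf,\pi_m\otimes\chi_p)\ne0
\]
have positive lower density. If $m=1$ and some odd prime unramified in $F_1$ divides the norm of the level exactly once, the hypothesis on the root number can be omitted.
\end{theorem}

The $L$-function here has degree $2\sum_j[F_j:\Q]$ over $\Q$. For elliptic curves the hypotheses can be read off from an equation.

\begin{corollary}\label{ell}
Let $E\colon y^2=x^3+ax+b$, with $a,b\in\OO$, be a modular elliptic curve over $F$ with $E(F)[2]=0$. Suppose that some odd prime unramified in $F$ divides $N_{F/\Q}(4a^3+27b^2)$ exactly once. Then for a set of rational primes $p$ of positive lower density, the twist $E^{(p)}$ satisfies $L(\hf,E^{(p)}/F)\ne0$, and its Mordell--Weil and Tate--Shafarevich groups over $F$ are finite.
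\end{corollary}

We have not removed the conditions modulo $2$. In particular, Theorem \ref{two} leaves open the case of two curves that both have rational $2$-torsion. In Theorem \ref{many} some condition besides the root number is needed. Indeed, the base change of the level one form of weight $18$ to a real quadratic field has root number $1$, yet each of its twists by a prime is a product of two $L$-functions of root number $-1$.

Our starting point is due to Ono and Skinner \cite{os}. Since $\theta\equiv1\pmod2$, a form of half-integral weight is congruent to one of integral weight, to which Galois representations apply. Multiplication by $\theta$ also appears in the recent work of Burungale and Tian \cite{bt}. As in Bella\"iche's study of coefficients at primes \cite{b}, we then work with the trace of a Galois representation over a Hecke algebra. The Shimura relation forces the square of this trace to be a scalar. We deduce that rather small sets of Galois elements already have enough traces to detect a non-zero coefficient.

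\section{Automorphic Background}\label{back}

We first collect the results that we shall quote. Congruences between $2$-adic integers are modulo the maximal ideal of $\overline\Z_2$. We write $X\doteq Y$ if $X=\zeta u^{1/4}Y$, where $\zeta$ is a root of unity of $2$-power order and $u$ is a quotient of odd positive integers. Such a factor $\zeta u^{1/4}$ is congruent to $1$.

Let $\Pi$ be a cuspidal Hilbert eigenform of parallel weight $w\ge2$ whose central character $\omega$ has finite order. By \cite{ca,t}, it has a continuous two-dimensional Galois representation $\rho_\Pi$ over the integers of a finite extension of $\Q_2$. At primes $\mf p$ dividing neither $2$ nor the level, $\rho_\Pi$ is unramified and
\begin{equation}\label{gal}
\tr\rho_\Pi(\Fr_{\mf p})=\lambda_\Pi(\mf p),\qquad \det\rho_\Pi(\Fr_{\mf p})=\omega(\mf p)N\mf p^{\,w-1}.
\end{equation}
For our newform $\pi$, let $\bar\rho$ be the reduction of $\rho_\pi$ and put $\tau=\tr\bar\rho$. As $\det\bar\rho=1$, we have $\tau(x^2)=\tau(x)^2$.

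The root number $\epsilon(\pi\otimes\chi_\xi)$ depends only on the square classes of $\xi$ at the real places and at the primes dividing $\mf n$. It equals $\chi_\xi(\mf n)\epsilon(\pi)$ if $\xi$ is totally positive and $\chi_\xi$ is unramified at those primes. We use \cite[Theorem B]{fh} in the following form.
\begin{enumerate}
\item[(FH)] If $\epsilon(\pi\otimes\chi_d)=1$, then for any finite set of places there is $\xi\in F^\times$, in the square class of $d$ at each of these places, with $L(\hf,\pi\otimes\chi_\xi)\ne0$.
\end{enumerate}

Let $\A$ be the adele ring of $F$, and let $\psi$ be the standard character of $\A/F$, equal to $e^{2\pi ix}$ at real places. Let $\tilde\pi^\xi$ be the theta lift of $\pi\otimes\chi_\xi$ to $\widetilde{SL}_2(\A)$ with respect to $x\mapsto\psi(\xi x)$. The following facts are due to Waldspurger \cite{w1,w2}; see also \cite[\S3]{bm}.
\begin{enumerate}
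\item[(W1)] We have $\tilde\pi^\xi\ne0$ if and only if $L(\hf,\pi\otimes\chi_\xi)\ne0$. The non-zero $\tilde\pi^\xi$ form a finite set of irreducible cuspidal representations. If $\tilde\pi$ is one of them, its $\xi$-th Fourier coefficient is not identically zero if and only if $\tilde\pi=\tilde\pi^\xi$.
\item[(W2)] Suppose $\tilde\pi^\xi\neq0$. At an odd prime where $\pi$ and $\psi$ are unramified, $\tilde\pi^\xi$ is unramified and has the same Satake parameter as $\pi$. If $\xi$ is totally positive, its real components are holomorphic discrete series of weight $k+\hf$.
\end{enumerate}

Write $h(a)$ for the standard lift of $\diag(a,a^{-1})$. For $\zz=\mathbf x+i\mathbf y$ in the product of $n$ upper half-planes, let $g_\zz$ be the usual upper triangular element taking $(i,\dots,i)$ to $\zz$, and put $e(\xi\zz)=\exp(2\pi i\sum_{v\mid\infty}\xi_v\zz_v)$. If $\varphi$ is a vector of lowest weight $k+\hf$ and $a$ is a finite idele, we have a Fourier expansion
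\begin{equation}
\varphi(g_\zz h(a))=N(\mathbf y)^{k/2+1/4}\sum_{\xi\gg0}c(\xi,a)e(\xi\zz).
\end{equation}
Suppose that $\varphi$ is spherical at a prime $\mf p$ as in (W2), and let $\varpi$ be a uniformizer there. Then $c(\xi,a)=0$ unless the ideal $\mf a=\xi a^2\OO$ is integral at $\mf p$. When it is, the Hecke eigenvalue equation is Shimura's relation \cite[\S5]{s2}
\begin{equation}\label{shim}
\lambda_\pi(\mf p)c(\xi,a)=u_1c(\xi,a\varpi)+u_2\mathbf 1_{\mf p\nmid\mf a}\,c(\xi,a)+u_3c(\xi,a\varpi^{-1}).
\end{equation}
Each $u_i$ is a fourth root of unity times a power of $N\mf p^{1/2}$, so $u_i\doteq1$.

Finally, let $\theta$ be the unary theta function attached to $\psi$, the Gaussian and the characteristic function of $\widehat\OO$. It is holomorphic of weight $\hf$ and spherical at odd primes where $\psi$ is unramified. It is an eigenvector of the center, and of each $h(u)$ with $u\in\widehat\OO^\times$, with eigenvalues of $2$-power order. For $a$ trivial at the primes above $2$,
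\begin{equation}\label{theta}
\theta(g_\zz h(a))\doteq N(\mathbf y)^{1/4}\sum_{x\in(a\OO)^{-1}}e(x^2\zz),
\end{equation}
with a factor that depends only on $a$.

\section{Arguing with Traces}\label{traces}

Let $S$ be a finite set of rational primes containing $2$ and the primes dividing $N\mf n$ or the discriminant of $F$. Let $\Gamma$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$, and let $G\subset\Gamma$ be the subgroup fixing $F$. Write $\Gamma^2$ and $G^2$ for the closed subgroups generated by squares; they have finite index.

Let $d$ be a positive integer prime to $S$. The Artin symbols of $d\OO$ and $d\Z$ define cosets
\[
\mathcal C\in G/G^2,\qquad \mathcal D\in\Gamma/\Gamma^2=\prod_{q\in S}\Z_q^\times/\Z_q^{\times2}.
\]
Thus $\Fr_p\in\mathcal D$ if and only if $p\in d\,\Z_q^{\times2}$ for all $q\in S$.

A \emph{trace system} for $(\pi,S,d)$ consists of a finite field $\F\subset\overline\F_2$, a finite commutative $\F$-algebra $A$, a finite $A$-algebra $B$, a continuous homomorphism $\rho\colon G\to B^\times$, an $A$-linear map $\tr\colon B\to A$, and a non-zero $\F$-linear map $\ell\colon A\to\F$. Writing $t=\tr\circ\rho$, we require the following.
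\begin{enumerate}
\item[(T1)] The function $t$ is invariant under conjugation, $t(1)=0$, and
\[
\rho(x)+\rho(x)^{-1}=t(x),\qquad t(x)^2=\tau(x)\in\F\qquad(x\in G).
\]
\item[(T2)] The $t(x)$ generate $A$. For $l\ge0$ we have $\ell(t(y_1)\cdots t(y_l))=0$ unless $y_1\cdots y_l\in\mathcal C$.
\item[(T3)] If $p\notin S$, $\Fr_p\in\mathcal D$ and $\ell\big(\prod_{\mf p\mid p}t(\Fr_{\mf p})\big)\ne0$, then $L(\hf,\pi\otimes\chi_p)\ne0$.
\end{enumerate}
Proposition \ref{exist} below provides a trace system whenever $\epsilon(\pi\otimes\chi_d)=1$ and $S$ contains a certain finite set $S_0(\pi)$. In this section we take that for granted and deduce our results.

Multiplying the first identity in (T1) by an element of $\rho(G)$ and taking traces gives
\begin{equation}\label{prod}
t(x)t(y)=t(xy)+t(xy^{-1}),\qquad\text{and so}\qquad t(x^2)=\tau(x).
\end{equation}
This has two consequences. First, for $l\ge1$,
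\begin{equation}\label{lin}
t(y_1)\cdots t(y_l)\ \text{ is a sum of elements $t(y)$ with }\ y\in y_1\cdots y_lG^2.
\end{equation}
Second, using also the Cayley--Hamilton theorem for $\bar\rho$,
\begin{equation}\label{four}
\tau(x)=0\quad\Longrightarrow\quad\rho(x^4)=1\ \text{ and }\ \bar\rho(x^4)=1.
\end{equation}

Both theorems rest on the next lemma, where it is essential that $t(x)^2$ lies in $\F$ and not merely in $A$.

\begin{lemma}\label{span}
Let $N$ be a normal subgroup of $G$ containing an element $z$ with $\tau(z)\ne0$. Then the $\F$-span of $\rho(N)$ contains $\rho(G^2)$.
\end{lemma}

\begin{proof}
We compute in $B$ and omit $\rho$ from the notation. The span $D$ of $N$ is an $\F$-subalgebra. It contains $t(x)=x+x^{-1}$ for every $x\in N$, and $t(z)$ is invertible in $D$ because $t(z)^2\in\F^\times$. As $B$ is finite, it suffices to prove that $y^2\in D$ for every $y\in G$.

By \eqref{prod} we have $t(yzy^{-1}z^{-1})=t(yz)^2+t(y^2z^2)$. Substituting $y^2=t(y)y+1$ and $z^2=t(z)z+1$ gives Fricke's identity in the form
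\[
t(yzy^{-1}z^{-1})=\tau(yz)+\tau(y)+\tau(z)+t(z)\,t(y)t(yz).
\]
The commutator lies in $N$, and therefore $t(y)t(yz)\in D$.

Next, from $y^{-1}=t(y)+y$ and $z^{-1}=t(z)+z$ we obtain
\begin{align*}
yzy^{-1}+y^{-1}zy&=t(y)(yz+zy),\\
t(yz)=yz+z^{-1}y^{-1}&=(yz+zy)+t(z)y+t(y)z^{-1}.
\end{align*}
Multiply the second line by $t(y)$, and use the first line together with $t(y)y=y^2+1$. The result is
\[
t(z)(y^2+1)=t(y)t(yz)+yzy^{-1}+y^{-1}zy+\tau(y)z^{-1}.
\]
Every term on the right lies in $D$, so $y^2\in D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Here $G=\Gamma$ and $\mathcal C=\mathcal D$. Let $S$ contain $S_0(f_1)$, $S_0(f_2)$ and a prime $r\nmid2N_1N_2$. Changing $d$ within its class modulo $8N_1N_2$, we may assume that it is positive, prime to $S$, and a non-residue modulo $r$. The root numbers are unchanged, and now $\mathcal C\ne\Gamma^2$.

Take trace systems for $f_1$ and $f_2$, and put $\Psi_i=\ell_i\circ t_i$. By (T2), $\Psi_i$ vanishes outside $\mathcal C$ and $\ell_i(1)=0$. Since $\ell_i\ne0$, it follows from \eqref{lin} that $\Psi_i$ is not identically zero. The functions $\Psi_i$ are locally constant. By (T3) and Chebotarev's theorem, it is therefore enough to find one $x$ with $\Psi_1(x)\Psi_2(x)\ne0$.

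Suppose there is none. Let $X\subset\mathcal C$ be the non-empty set on which $\Psi_2\ne0$, and let $M\subset B_1$ be the span of $\rho_1(X)$ over the field of the first system. Then $\ell_1\circ\tr$ vanishes on $M$.

By hypothesis there is $z_0\in\Gamma$ with $\tau_1(z_0)\ne0$. Let $z$ be any conjugate of $z_0^4$. By \eqref{prod}, $t_i(z)=\tau_i(z_0)^2$ is a scalar for $i=1,2$. We claim that for each $x\in X$, at least one of $xz$ and $xz^{-1}$ lies in $X$. If $\tau_2(z_0)=0$, this holds because $\rho_2(z)=1$ by \eqref{four}. Otherwise it holds because
\[
\Psi_2(xz)+\Psi_2(xz^{-1})=t_2(z)\Psi_2(x)\ne0.
\]
Now $\rho_1(xz)+\rho_1(xz^{-1})=t_1(z)\rho_1(x)$ lies in $M$. By the claim one of the two summands lies in $M$, and hence both do.

Thus $M$ is stable under right multiplication by $\rho_1(N)$, where $N$ is the normal subgroup generated by $z_0^4$. Since $\tau_1(z_0^4)\ne0$, Lemma \ref{span} shows that $M$ is stable under $\rho_1(\Gamma^2)$. So $M$ contains $\rho_1(\mathcal C)$, and $\Psi_1$ vanishes identically, which is a contradiction.
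\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Let $S$ contain every $S_0(\pi_j)$, and let $\Gamma_0\subset\Gamma$ be the open normal subgroup fixing the Galois closure of $F_1\cdots F_m$. We first treat a single form $\pi=\pi_j$ over $F=F_j$.

Write $\Gamma=\sigma_1G\sqcup\dots\sqcup\sigma_nG$ with $\sigma_1=1$. The \emph{coordinates} of $x\in\Gamma_0$ are the elements $x_i=\sigma_i^{-1}x\sigma_i$ of $G$. If $x$ is a Frobenius element at $p$, they are Frobenius elements at the $n$ primes of $F$ above $p$. If moreover $x\in\mathcal D$, then $p/d$ is totally positive and a square at all primes above $S$, so $p\OO$ and $d\OO$ have the same Artin symbol in $G/G^2$. By the density of Frobenius elements,
\begin{equation}\label{transfer}
x_1\cdots x_n\in\mathcal C\qquad\text{for all }x\in\Gamma_0\cap\mathcal D.
\end{equation}

We choose $d$, together with an element $\gamma\in\Gamma_0\cap\mathcal D$, so that
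\begin{equation}\label{gamma}
\epsilon(\pi\otimes\chi_d)=1,\qquad\bar\rho(\gamma_i)=1\quad(i>1).
\end{equation}
If $\epsilon(\pi)=1$, take $d=1$ and $\gamma=1$. Otherwise $m=1$, and some odd prime $r$ unramified in $F$ divides $N\mf n$ exactly once. Then just one prime $\mf r$ above $r$ divides $\mf n$; it has degree one and divides $\mf n$ once. Take $d$ to be a non-square unit at $r$ and a square unit at the other primes of $S$. Then $\chi_d(\mf n)=-1$, so $\epsilon(\pi\otimes\chi_d)=1$. An inertia group at $r$ is contained in $\Gamma_0$ and meets $\mathcal D$; let $\gamma$ lie in the intersection. Each $\gamma_i$ lies in an inertia group of $G$ at a prime above $r$, and this prime is $\mf r$ for just one $i$, since $F_{\mf r}=\Q_r$. After conjugating $\gamma$ we may assume that $i=1$, and \eqref{gamma} follows.

Take a trace system for $(\pi,S,d)$, and define a locally constant function on $\Gamma_0$ by
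\[
\Psi(x)=\ell\big(t(x_1)\cdots t(x_n)\big).
\]
In view of (T3), we want $x\in\Gamma_0\cap\mathcal D$ with $\Psi(x)\ne0$.

By Chebotarev's theorem, applied to the residual representations, there is a prime outside $S$ that isolates $\pi$. Let $z\in\Gamma_0\cap\Gamma^2$ be the fourth power of a Frobenius element at this prime, chosen so that the odd eigenvalue belongs to the first coordinate. Then $\tau(z)\ne0$, while by \eqref{four} both $\rho$ and $\bar\rho$ are trivial on $z_i$ for $i>1$. For $\sigma\in\Gamma$, the $i$-th coordinate of $\sigma z\sigma^{-1}$ is conjugate in $G$ to $z_l$, where $\sigma^{-1}\sigma_i\in\sigma_lG$. Hence
\begin{equation}\label{coord}
\rho\text{ and }\bar\rho\text{ are trivial on }(\sigma z\sigma^{-1})_i\text{ unless }\sigma\in\sigma_iG.
\end{equation}

Put
\[
x=\gamma\prod_{i=2}^n\sigma_iz\sigma_i^{-1}\in\Gamma_0\cap\mathcal D,\qquad u=t(x_2)\cdots t(x_n).
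\]
By \eqref{gamma} and \eqref{coord}, $\bar\rho(x_i)=\bar\rho(z)$ for $i>1$. Therefore $u^2=\tau(z)^{n-1}\in\F^\times$. By (T2) there is a product $w=t(y_1)\cdots t(y_l)$ with $\ell(w)\ne0$ and $y_1\cdots y_l\in\mathcal C$. Then
\[
\ell\big(u\cdot u\,t(z)^2w\big)=\tau(z)^n\ell(w)\ne0.
\]
By \eqref{lin} and \eqref{transfer}, $u\,t(z)^2w$ is a sum of elements $t(y)$ with $y\in x_1G^2$. So $\ell(u\,t(y))\ne0$ for some $y\in x_1G^2$.

Let $N\subset\Gamma_0\cap\Gamma^2$ be generated by the $G$-conjugates of $z$. By Lemma \ref{span}, $\rho(y)$ is an $\F$-linear combination of elements $\rho(x_1\nu)$ with $\nu\in N$. Hence $\ell(u\,t(x_1\nu))\ne0$ for some $\nu\in N$. But \eqref{coord} gives $\rho(\nu_i)=1$ for $i>1$, and so
\[
\Psi(x\nu)=\ell(u\,t(x_1\nu))\ne0.
\]
When $m=1$, the theorem now follows from (T3) and Chebotarev's theorem.

When $m>1$ we have $d=1$ and $\gamma=1$. For each $j$ we have found $x^{(j)}\in\Gamma_0\cap\Gamma^2$ with $\Psi_j(x^{(j)})\ne0$, and it lies in the group generated by the fourth powers of the Frobenius elements at a prime isolating $\pi_j$. For $i\ne j$, all eigenvalues of $\pi_i$ above that prime reduce to zero. By \eqref{four}, the homomorphism $\rho$ belonging to $\pi_i$ is trivial on all coordinates of $x^{(j)}$ relative to $F_i$. Consequently
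\[
\Psi_j(x^{(1)}\cdots x^{(m)})=\Psi_j(x^{(j)})\ne0
\]
for every $j$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ell}]
Let $r$ be the given prime. The discriminant of $E$ has valuation one at a prime $\mf r\mid r$ of degree one, and is a unit at the other primes above $r$. So $E$ has multiplicative reduction at $\mf r$, and $r$ divides the norm of the conductor exactly once. Moreover, inertia at $\mf r$ acts on $\bar\rho=E[2]$ through a transposition. Since $E(F)[2]=0$, the image of $\bar\rho$ is $S_3$.

As in the last proof, there is an inertia element $\gamma\in\Gamma_0$ at $r$ such that $\bar\rho(\gamma_1)$ is a transposition and $\bar\rho(\gamma_i)=1$ for $i>1$. Choose $\sigma\in G$ with $\bar\rho(\sigma)$ of order $3$. Under $\bar\rho$, the first coordinate of $\gamma\sigma\gamma\sigma^{-1}$ has order $3$ and the others are trivial. By Chebotarev's theorem there is thus an isolating prime, and Theorem \ref{many} applies.

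For $p\ne r$, the prime $\mf r$ divides the conductor of $E^{(p)}$ exactly once. Under this condition, Zhang \cite[Theorem A]{z} shows that a non-zero central value implies the finiteness of both groups.
\end{proof}

It remains to construct trace systems.

\section{Congruences Modulo 2}

We shall multiply a form in $\tilde\pi^\xi$ by $\theta$ and extend the product from $SL_2$ to $GL_2$. This requires a central character.

\begin{lemma}\label{char}
Every continuous character $\varepsilon$ of $\mu_2(\A)/\mu_2(F)$ extends to a Hecke character of $2$-power order.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the finite set of places at which $\varepsilon$ is non-trivial, and let $\mf f_0$ be $4$ times the product of the finite primes in $\Sigma$. Let $U$ be the group of totally positive units congruent to $1$ modulo $\mf f_0$. By Chevalley's theorem \cite{ch}, there is a multiple $\mf f$ of $\mf f_0$ such that every unit congruent to $1$ modulo $\mf f$ lies in $U^2$.

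Suppose that $\zeta\in\mu_2(\A)$ has trivial image in the narrow ray class group modulo $\mf f$. Then $\zeta=\alpha yu$, where $\alpha\in F^\times$, $y$ is archimedean and totally positive, and $u\in\widehat\OO^\times$ is congruent to $1$ modulo $\mf f$. So $\alpha$ is a unit with $\alpha^2\equiv1\pmod{\mf f}$, and $\pm\alpha\in U$ for one choice of sign. It follows that $\pm\zeta_v=1$ for all $v\in\Sigma$, whence $\varepsilon(\zeta)=1$. Thus $\varepsilon$ extends to a character of the ray class group, and we take its $2$-primary part.
\end{proof}

For each of the finitely many $\tilde\pi$ in (W1), the products $\varphi\theta$ with $\varphi\in\tilde\pi$ are automorphic functions on $SL_2(\A)$ which transform under $\mu_2(\A)$ by a single character. Fix an extension $\omega$ of it by Lemma \ref{char}. Let $S_0(\pi)$ be a finite set of rational primes containing $2$ and the primes below $\mf n$, the different of $F$ and the conductors of these characters $\omega$. We take it so large that the primes above it generate the class group of $F$.

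From now on $S\supset S_0(\pi)$, and $d$ is a positive integer prime to $S$ with $\epsilon(\pi\otimes\chi_d)=1$. Let $F_S$ and $\OO_S$ be the products of the completions at the primes above $S$, and let $\I$ be the group of finite ideles whose components at these primes are $1$. Put
\[
\Xi=\{\xi\in F:\ \xi\gg0,\ \xi\in d\,\OO_S^{\times2}\}.
\]
By class field theory, the ideals $\xi a^2\OO$ with $\xi\in\Xi$ and $a\in\I$ are exactly the fractional ideals prime to $S$ whose Artin symbol is $\mathcal C$.

By (FH), and after multiplication by a square, there is $\xi_0\in\Xi$ with $L(\hf,\pi\otimes\chi_{\xi_0})\ne0$. Note that $\xi_0$ need be neither prime nor rational. Put $\tilde\pi=\tilde\pi^{\xi_0}$. If $\varphi\in\tilde\pi$ has lowest weight, then $\varphi\theta$ is a holomorphic cusp form of weight $k+1$. By \eqref{theta}, its Fourier coefficients at $a\in\I$ are, up to a factor $\doteq1$ depending only on $a$,
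\begin{equation}\label{bdef}
b(\xi,a)=\sum_{x\in(a\OO)^{-1}}c(\xi-x^2,a).
\end{equation}

\begin{lemma}\label{form}
There is a vector $\varphi\in\tilde\pi$ of lowest weight, spherical outside $S$, with the following properties.
\begin{enumerate}
\item[(i)] It is an eigenvector of every $h(u)$, $u\in\OO_S^\times$, with eigenvalues of $2$-power order.
\item[(ii)] For $a\in\I$, we have $c(\xi,a)=0$ unless $\xi\in\Xi$ and $\xi a^2\OO$ is integral.
\item[(iii)] The $c(\xi,a)$ with $a\in\I$ are $2$-adic integers, and at least one is a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any non-zero vector of lowest weight that is spherical outside $S$. By (W1) and irreducibility, its $\xi_0$-th Fourier coefficient is a non-zero function on the group. Use the Iwasawa decomposition away from $S$, and translate the vector at the primes above $S$. We may then assume that $c(\xi_0,a_0)\ne0$ for some $a_0\in\I$.

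The $h(u)$ with $u\in\OO_S^\times$ generate a compact abelian group. Passing to an eigencomponent, we may assume that this group acts on our vector by a character of finite order. Write this character as $\eta\mu^2$, where $\eta$ has $2$-power order and $\mu$ is a character of $\OO_S^\times$ of odd order.

Let $\beta$ be the function on $F_S$ equal to $\mu^{-1}$ on $d\,\OO_S^{\times2}$ and to zero elsewhere. Integrate the translates of our vector by $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $x\in F_S$, against the Fourier transform of $\beta$. This multiplies $c(\xi,a)$ by $\beta(\xi a_S^2)$ for every finite idele $a$. Since $\beta(u^2x)=\mu(u)^{-2}\beta(x)$, the new vector has eigencharacter $\eta$. It satisfies (i) and (ii), and still $c(\xi_0,a_0)\ne0$.

For (iii) it suffices, by scaling, to show that the valuations of the $c(\xi,a)$ attain a minimum. Every $a\in\I$ can be written as $\alpha a'u$, where $a'$ belongs to a fixed finite subset of $\I$, $\alpha\in F$ is totally positive, and $u\in\widehat\OO^\times$. Here $\alpha$ is a unit above $S$. Automorphy and (i) give $c(\xi,a)\doteq c(\alpha^2\xi,a')$, so we need only consider one $a$ at a time.

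For fixed $a$, the series $\sum b(\xi,a)e(\xi\zz)$ is a Hilbert cusp form of integral weight on a congruence subgroup. Such forms have a basis with coefficients in the ring of integers of a number field \cite{s1,r}. Hence the $b(\xi,a)$ lie in a finitely generated subgroup of $\C$. By \eqref{bdef} and induction on the trace of $\xi$, the $c(\xi,a)$ lie in the same subgroup. In $\overline\Q_2$ this is a bounded subset of a finite extension of $\Q_2$, so the minimum is attained.
\end{proof}

Fix such a $\varphi$. The terms $x$ and $-x$ in \eqref{bdef} are equal, and therefore
\begin{equation}\label{cong}
b(\xi,a)\equiv c(\xi,a)\qquad(a\in\I).
\end{equation}

\begin{lemma}\label{eigen}
There are cuspidal Hilbert eigenforms $\Pi_1,\dots,\Pi_J$ of parallel weight $k+1$ and central character $\omega$, unramified outside $S$, and constants $\alpha_j$, such that the function
\[
\Lambda(\mf a)=\sum_{j=1}^J\alpha_j\lambda_{\Pi_j}(\mf a)
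\]
on integral ideals prime to $S$ has the following property. If $\mf a=\xi a^2\OO$ with $\xi\in\Xi$ and $a\in\I$, then $\Lambda(\mf a)\doteq b(\xi,a)$. For all other $\mf a$ we have $\Lambda(\mf a)=0$.
\end{lemma}

\begin{proof}
Let $Z$ be the center of $GL_2$, and let $K$ be the product of the groups $GL_2(\OO_v)$ over the finite places not above $S$. Then $H=Z(\A)SL_2(\A)K$ is an open subgroup of $GL_2(\A)$. Define a function on $H$ by
\[
\Phi(\zeta g\kappa)=\omega(\zeta)\,(\varphi\theta)(g)\qquad(\zeta\in Z(\A),\ g\in SL_2(\A),\ \kappa\in K).
\]
To see that this is well defined, note that an element of $K$ with square determinant is a unit scalar times an element of $K\cap SL_2(\A)$. The character $\omega$ is trivial on the first factor, and $\varphi\theta$ is invariant under the second. The only remaining ambiguity is by $\mu_2(\A)$, under which $\varphi\theta$ transforms by $\omega$.

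If $g\in GL_2(F)\cap H$, then $F(\sqrt{\det g})$ is unramified at every place and split at the primes above $S$. These primes generate the class group, so $\det g$ is a square in $F$. Thus $GL_2(F)\cap H=Z(F)SL_2(F)$, and $\Phi$ extends to a left $GL_2(F)$-invariant function on $GL_2(F)H$. Extend it by zero to $GL_2(\A)$. The result is a holomorphic cusp form of weight $k+1$ and central character $\omega$, invariant under $K$. So it is a finite sum of $K$-invariant lowest weight vectors $\Phi_j$ in distinct cuspidal representations $\Pi_j$.

For $u\in\OO_S^\times$, the matrix $\diag(u^2,1)=u\cdot\diag(u,u^{-1})$ multiplies $\Phi$, and hence every $\Phi_j$, by one and the same root of unity of $2$-power order. The $\xi$-th Fourier coefficient of $\varphi\theta$ at $g_\zz h(a)$ is
\[
\sum_jW_j\big(\diag(\xi,1)\,g_\zz\diag(a,a^{-1})\big),
\]
where $W_j$ is the Whittaker function of $\Phi_j$. For $\xi\in\Xi$, $a\in\I$ and $\mf a=\xi a^2\OO$, this value of $W_j$ is the product of the three factors
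\[
N(\xi\mathbf y)^{(k+1)/2}e(\xi\zz),\qquad W_{j,S}(\diag(\xi,1)),\qquad\omega(a)^{-1}N\mf a^{-(k+1)/2}\lambda_{\Pi_j}(\mf a),
\]
from the real places, the primes above $S$ and the other primes. The middle factor is $W_{j,S}(\diag(d,1))$ times a root of unity of $2$-power order independent of $j$. This proves the first assertion, with $\alpha_j=W_{j,S}(\diag(d,1))$.

To obtain the second, multiply $\Lambda(\mf a)$ by the average of $\chi(\mathcal C)\chi(\mf a)$ over the characters $\chi$ of $G/G^2$. This replaces the $\Pi_j$ by their twists $\Pi_j\otimes\chi$, which have the same weight and central character and are unramified outside $S$.
\end{proof}

Let $R$ be the ring of integers of a finite extension of $\Q_2$ which contains the $\alpha_j$, and over whose integers $\rho_\pi$ and all $\rho_{\Pi_j}$ are defined. Let $\mf l$ be the maximal ideal of $R$ and put $\F=R/\mf l$. The $\rho_{\Pi_j}$ together give a homomorphism
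\[
\hat\rho\colon G\to GL_2(R^J).
\]
By \eqref{gal}, its determinant is a single character $\delta\colon G\to R^\times$, and $\delta\equiv1$.

Put $T(\mf a)=(\lambda_{\Pi_j}(\mf a))_j\in R^J$, with $T(\mf a)=0$ if $\mf a$ is not integral. The Hecke relations read
\begin{equation}\label{hecke}
T(\mf p)T(\mf a)=T(\mf a\mf p)+\delta(\Fr_{\mf p})T(\mf a\mf p^{-1}).
\end{equation}
So the $R$-span $\T$ of the $T(\mf a)$, for $\mf a$ prime to $S$, is the algebra generated by the $T(\mf p)$. It is closed in $R^J$, and therefore contains $\tr\hat\rho(x)$ for all $x\in G$.

We regard $\Lambda$ as the linear form $(T_j)_j\mapsto\sum\alpha_jT_j$ on $\T$. By Lemmas \ref{form} and \ref{eigen} and the congruence \eqref{cong}, it maps $\T$ into $R$ but not into $\mf l$, and
\begin{equation}\label{final}
\Lambda\big(T(\xi a^2\OO)\big)\equiv c(\xi,a)\qquad(\xi\in\Xi,\ a\in\I).
\end{equation}
Let $I$ be the ideal of those $T\in\T$ for which $\Lambda(T\T)\subset\mf l$. It contains $\mf l\T$.

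\begin{lemma}\label{square}
For every $x\in G$, the image of $(\tr\hat\rho(x))^2$ in $\T/I$ is $\tau(x)$.
\end{lemma}

\begin{proof}
By continuity and Chebotarev's theorem we may assume that $x=\Fr_{\mf p}$. Let $\mf a$ be integral and prime to $S$. Applying \eqref{hecke} twice gives
\[
T(\mf p)^2T(\mf a)=T(\mf a\mf p^2)+(1+\mathbf 1_{\mf p\mid\mf a})\,\delta(x)T(\mf a)+\delta(x)^2T(\mf a\mf p^{-2}).
\]
The middle coefficient is congruent to $\mathbf 1_{\mf p\nmid\mf a}$. If $\mf a=\xi a^2\OO$ with $\xi\in\Xi$ and $a\in\I$, then \eqref{final} and Shimura's relation \eqref{shim} yield
\[
\Lambda\big(T(\mf p)^2T(\mf a)\big)\equiv c(\xi,a\varpi)+\mathbf 1_{\mf p\nmid\mf a}\,c(\xi,a)+c(\xi,a\varpi^{-1})\equiv\lambda_\pi(\mf p)\Lambda(T(\mf a)).
\]
For all other $\mf a$, the two outer expressions vanish. Hence $T(\mf p)^2-\lambda_\pi(\mf p)\in I$.
\end{proof}

We can now assemble the trace system. Let $\mathbb B\subset M_2(R^J)$ be the $\T$-span of $\hat\rho(G)$, and put
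\[
A=\T/I,\qquad B=\mathbb B/I\mathbb B.
\]
These are finite $\F$-algebras. The maps $\hat\rho$, the matrix trace and $\Lambda$ induce $\rho\colon G\to B^\times$, $\tr\colon B\to A$ and a non-zero $\ell\colon A\to\F$.

Property (T1) follows from Lemma \ref{square} and the Cayley--Hamilton theorem, since $\delta\equiv1$ and $2=0$ in $A$. In (T2), the $t(x)$ generate $A$ by construction, and for the vanishing statement we may take the $y_i$ to be Frobenius elements at primes $\mf p_i$. By \eqref{hecke}, $T(\mf p_1)\cdots T(\mf p_l)$ is a combination of elements $T(\mf a)$ with $\mf a$ equal to $\mf p_1\cdots\mf p_l$ up to a square. By Lemma \ref{eigen}, $\Lambda$ vanishes on these unless their Artin symbol is $\mathcal C$.

Finally, if $p\notin S$ and $\Fr_p\in\mathcal D$, then $p\in\Xi$ and $p\OO$ is square-free. By \eqref{final}, $\ell\big(\prod_{\mf p\mid p}t(\Fr_{\mf p})\big)$ is the reduction of $c(p,1)$. If it is non-zero, then $L(\hf,\pi\otimes\chi_p)\ne0$ by (W1). This is (T3). We record the conclusion.

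\begin{prop}\label{exist}
For every newform $\pi$ there is a finite set of primes $S_0(\pi)$ with the following property. If $S\supset S_0(\pi)$ is finite, and $d$ is a positive integer prime to $S$ with $\epsilon(\pi\otimes\chi_d)=1$, then a trace system for $(\pi,S,d)$ exists.
\end{prop}

With this, the proofs in Section \ref{traces} are complete.

\end{document}
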